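# Logarithmic conformal covariance of the height variables of the planar Abelian sandpile

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that all multipoint correlations of all four height variables of the square-lattice sandpile have a scaling limit, in every bounded simply connected domain and in the plane. The four limits are linear combinations of a primary field and a logarithmic partner, whose transformation law under conformal maps we determine. This establishes the bulk scaling conjecture of Piroux–Ruelle and Jeng–Piroux–Ruelle in these geometries. In particular, two heights larger than one have covariance of order $r^{-4}\log^2 r$, with the predicted constant.

## 1. Introduction

Adame-Carrillo [1] constructed a Virasoro action of central charge $-2$ on lattice symplectic fermions. The wider aim is to identify lattice observables with the fields of a logarithmic conformal field theory. A central prediction of this kind concerns the Abelian sandpile: its four height variables should scale to combinations of a primary field $\phi$ and a logarithmic partner $\psi$ [20, 9, 24]. The partner is not expected to be a local symplectic-fermion field [22].

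**Previous results.** Majumdar and Dhar [17] computed the height-one covariance, and Dürre [6] proved conformal covariance of the height-one field. This was extended to local spanning-tree patterns and local fermionic fields in [10, 4, 2].

Higher heights are nonlocal functions of the spanning tree. Their one-site probabilities are known [23, 12], and correlations containing *one* bulk height larger than one have been computed in the plane and half-plane [9, 21, 22]. For two such heights there were conformal predictions and simulations, most recently [15]. Elvidge and Járai [7] list the multipoint problem as open, as well as the one-point problem in general domains.

**Results.** Let $D$ be a bounded simply connected domain. Let $D_\delta$ be the graph on $\delta\mathbb Z^2\cap D$ in which edges not contained in $D$ lead to a sink. Let $h\in\{1,2,3,4\}^{D_\delta}$ be a uniform recurrent configuration. For $D=\mathbb C$ we use the infinite-volume limit [3], whose one-site probabilities are denoted $P_m$. Thus $P_1=2(\pi-2)/\pi^3$. Put

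$$\alpha_1=0,\qquad \alpha_2=1,\qquad \alpha_3=\frac{8-\pi}{2(\pi-2)},\qquad \alpha_4=-\frac{\pi+4}{2(\pi-2)},$$

$$X_m^\delta(x)=\delta^{-2}\Big[\mathbf 1_{h(x)=m}-P_m-\alpha_m\log(1/\delta)\big(\mathbf 1_{h(x)=1}-P_1\big)\Big].$$

**Theorem.** There are constants $\beta_m$, with $\beta_1=1$ and $\beta_2=0$, and multilinear correlation functions $\langle\cdots\rangle_D$ of fields $\phi,\psi,\rho,\bar\rho$ at distinct points, such that the following hold.

1. If $x_i^\delta\to z_i$, where $z_1,\dots,z_n\in D$ are distinct, then
$$\mathbb E\prod_{i=1}^n X^\delta_{m_i}(x_i^\delta)\longrightarrow\Big\langle\prod_{i=1}^n(\alpha_{m_i}\psi+\beta_{m_i}\phi)(z_i)\Big\rangle_D .$$

2. Let $f:D\to\tilde D$ be a conformal map between bounded simply connected domains. Correlations in $D$ equal those in $\tilde D$ after the following substitutions, with the fields on the right placed at $f(z)$:
$$\phi\mapsto|f'|^2\phi,\qquad \rho\mapsto\overline{f'}\,\rho-\frac{P_1}{8}\,\overline{f''/f'},$$
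$$\psi\mapsto|f'|^2\big(\psi-\log|f'|\,\phi\big)+\operatorname{Re}\Big(\frac{f''}{f'}\,\overline{f'}\,\rho\Big)-\frac{P_1}{16}\Big|\frac{f''}{f'}\Big|^2 .$$

3. Statement 1 holds for $D=\mathbb C$. So does statement 2, for $\phi,\psi$ and affine $f$.

The auxiliary field $\rho$ is the limit of a lattice insertion defined in Section 2.

**Corollary.** On $\mathbb Z^2$ there are constants $c_{mm'}$ such that, as $r=|x|\to\infty$,

$$\mathbb P\big(h(0)=m,\,h(x)=m'\big)-P_mP_{m'}=-\frac{P_1^2}{2r^4}\Big(\alpha_m\alpha_{m'}\log^2r+c_{mm'}\log r+o(\log r)\Big).$$

We do not construct the Virasoro module generated by $\psi$, and we do not give closed forms for its multipoint functions.

**Method.** We explore the uniform spanning tree (UST) towards each marked site until at most three arms remain. Four arms have exponent larger than two, so this happens at a macroscopic scale, with an integrable tail. The remaining one-site problem, on a graph with at most three terminals, can be solved by determinants.

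**Tools.** We use Wilson's algorithm and the stochastic monotonicity of the UST under wiring and deletion [16]. We also use the Beurling, Harnack, gradient and potential-kernel estimates [13], and the following three results.

- **(F)** Fomin's identity [8]. Let $\Delta$ be a Laplacian with Dirichlet vertices and with weights on its steps. Take a minor of its path-sum kernels (Green function, harmonic measures, excursion kernel) and multiply it by $\det\Delta$. The result is the signed sum over systems of disjoint self-avoiding paths from the row vertices to the column vertices. Each system is weighted by its step weights and by the determinant of $\Delta$ on the unused vertices.
- **(P)** In a smooth Jordan domain with one wired and one free arc, the UST Peano curve converges in law, uniformly modulo parametrization, to chordal $\mathrm{SLE}_8$ [14].
- **(M)** Condition a simple random walk from $0$ to reach distance $n$ before hitting a given subset of the left half-plane. It then exits with argument in $[-\pi/4,\pi/4]$ with probability bounded below [19, Section 3].

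Laplacians are degree minus adjacency. Planar vectors are identified with complex numbers.

## 2. Heights and acyclic digraphs

Call the neighbours of a marked site $x$ its *nodes*, numbered $1,\dots,4$ counterclockwise. Let $\nu_i$ be the unit vector from $x$ towards node $i$.

A *gadget* is a set of arrows between nodes, or a formal linear combination of such sets. Write $[i;A]$ for the arrows from $i$ to all nodes of $A$, use products for unions, and write $o$ for the empty set of arrows.

Given gadgets at the marked sites, delete those sites. A *configuration* assigns an outgoing edge to every remaining vertex other than the sink and the tails of gadget arrows. Let $[\![g_1\cdots g_n]\!]$ be the number of configurations that are acyclic together with the gadget arrows, divided by the number of spanning trees of the original graph.

The gadget $\langle ij\rangle=[i;j]+[j;i]$ has the effect of identifying $i$ and $j$. Linear combinations of $o$ and of gadgets that only identify nodes are called *undirected*. For $A\neq\emptyset$ put

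$$b_A=\sum_{O\subset A^c}\ \prod_{i\in O}[i;A],\qquad e_l=\sum_{|A|=l}b_A .$$

Inserting $b_A$ amounts to keeping $x$ and giving it arrows to all of $A$; the set $O$ consists of the nodes pointing to $x$. In particular, inserting $e_1$ has no effect. We define

$$\rho^\delta=-\frac{\pi P_1}{4\delta}\sum_i\nu_i\,b_{\{i\}} .$$

**Lemma 1.** We have $\mathbb P(h(x_i)=m_i\text{ for all }i)=[\![\mathsf h_{m_1}\cdots\mathsf h_{m_n}]\!]$, where

$$\mathsf h_1=e_4=o,\quad \mathsf h_2=e_3-3e_4,\quad \mathsf h_3=e_2-2e_3+3e_4,\quad \mathsf h_4=e_1-e_2+e_3-e_4 .$$

*Proof.* We use a version of the burning algorithm [5, 18]. Start with the sink burnt. Repeatedly test the first untested edge joining a burnt vertex to an unburnt one. A vertex $v$ ignites at its $(5-h(v))$-th test, and $h$ is recurrent exactly when everything burns.

At unmarked vertices, replace this rule by ignition when a preassigned edge is tested. If heights, respectively preassigned edges, are independent and uniform, then under both rules a test ignites $v$ with conditional probability one over its number of untested edges. So the two rules have equally many successful assignments.

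The rule at $x_i$ is a monotone Boolean function of its burnt neighbours. Hold $x_i$ unburnt and let the fire spread. Success means that the resulting set satisfies the rule at $x_i$, and that the fire finishes once $x_i$ is lit. Success is therefore linear in each rule separately.

Expand the threshold rules, one site at a time, in the rules "all of $A$ is burnt". For these rules, success is acyclicity. Inclusion–exclusion gives the stated coefficients. ∎

For three nodes define

$$T=[i;jk]+[j;ik]+[k;ij],\qquad U=\tfrac12\big(\langle ij\rangle+\langle jk\rangle+\langle ki\rangle\big).$$

Let $T_*$ be the sum of $T$ over the four triples. Let $T^{i,i+1}$ be $T$ on the three nodes obtained by identifying $i$ and $i+1$. For example, $T^{34}=[3;12][4;12]+\langle34\rangle([1;23]+[2;14])$. We claim that

$$e_2=6o+T_*+\tfrac12\sum_iT^{i,i+1}-\tfrac12\big(\langle12\rangle\langle34\rangle+\langle23\rangle\langle41\rangle\big).\tag{1}$$

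Group the terms by their sets of tails. Then (1) follows from

$$[i;j][l;jk]+[l;k][i;jk]=[i;jk][l;jk]+[i;j][l;k],$$

which holds for acyclicity indicators in the presence of any other arrows. Indeed, suppose a digraph containing $i\to j$ and $l\to k$ is acyclic. The additional arrows $l\to j$ and $i\to k$ cannot each create a cycle, and no cycle can use both. Either possibility would give a cycle in the original digraph.

## 3. Polygons and states

Each edge and its dual are the diagonals of a square *tile*. A spanning tree and its dual cut every tile into two triangles, and the Peano curve runs through these triangles.

A *polygon* is a simply connected union of such triangles whose boundary alternates between $k$ primal paths (wired arcs) and $k$ dual paths (free arcs). These arcs are separated by $2k$ tile sides, called *tips*. The graph $H$ of the polygon consists of the edges whose tiles it contains, with each wired arc contracted to a *terminal*.

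Suppose $H$ contains one marked site. Choose a nonempty set $S$ of terminals as roots, and define configurations with $S$ in place of the sink. The *type* of an acyclic configuration records $S$ and the set of roots reachable from each other terminal. The *state* of a gadget is the vector of configuration counts, indexed by type. Identity (1) holds for states too, because reachability can be tested by adding arrows from roots to terminals.

For $k\le3$, the state of $g$ is determined by entries $(g_S;\,g_{b\to a};\,g_{b\to ac})$. Here $g_S$ is the total count with root set $S$. The other two entries have $S=\{a,c\}$, with the third terminal $b$ reaching only $a$, or both roots. For $k=2$ we set $g_{b\to a}=g_{\{a\}}$, and our formulas for this entry hold with $c$ omitted.

Let $Z_S$ count spanning forests rooted at $S$, and let $Z$ count those rooted at all terminals. Let $u_a$ be the harmonic measure of $a$ among all terminals, and $C_{ab}$ the excursion kernel. The state of $e_1$ is $(Z_S;\,ZC_{ab};\,0)$.

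In a formula for $g_S$, the Green function $G$ vanishes on $S$. In a formula for $g_{b\to a}$, it vanishes on all terminals. We write $G_v=G(v,\cdot)$.

## 4. The one-site problem

In this section $k\le3$. All quantities refer to $H$ with $x$ deleted and, possibly, two adjacent nodes identified. This graph lies in an annulus, with nodes on the inner boundary and terminals on the outer boundary.

An *angle function* is a real function $\Theta$ on the vertices of the lift to the universal cover of the annulus. It increases by $1$ per counterclockwise turn, and by $1/k$ between consecutive terminals. Put $\xi(v,w)=\Theta(w)-\Theta(v)$ and

$$I(f,g)=\sum_{(v,w)\text{ oriented edge}}\xi(v,w)f(v)g(w),\qquad u'(v)=I(G_v,u).$$

The form $I$ is antisymmetric. Differentiating a twisted Laplacian to count forests is an idea of Kenyon and Wilson [12]. We need a version that also records which root a terminal reaches.

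**Lemma 2.** Label the nodes of $T$ counterclockwise by $1,2,3$, and let $\Theta$ increase by $1/3$ between consecutive ones. For functions on these nodes write $f\wedge g=\det(1,f,g)$, and put $\mathcal A=I(G_2-G_1,G_3-G_1)$. Then

$$(U-T)_S=3Z_S\mathcal A,\qquad (U-T)_{b\to ac}=-Z|u_a\wedge u_b|,$$

$$(U-T)_{b\to a}=Z\Big(3C_{ab}\mathcal A+2u_a\wedge u_b'-u_a'\wedge u_b-\det(u_a,u_b,1')+\tfrac12|u_a\wedge u_b|\Big).$$

*Proof.* Give each step the weight $e^{t\xi}$. Principal minors of the Laplacian are even in $t$, by transposition. So the derivative of (F) at $t=0$ counts forests weighted by the total $\xi$-length of their distinguished paths. The derivatives of $G(i,j)$ and $u_a(i)$ are $I(G_i,G_j)$ and $u_a'(i)$.

We use one planar fact. If nodes $i$ and $i+1$ are joined, and the third node is joined disjointly to a terminal, then the path from $i$ to $i+1$ has length $1/3$.

Both $T$ and $U$ count forests with one tree $K$ containing no root. For $T$, this tree contains one node; for $U$, one or two. The quantity $Z_S\mathcal A=Z_S\sum_iI(G_i,G_{i+1})$ sums the lengths of the paths in $K$ from $i$ to $i+1$. A forest contributes $1/3$ if $K$ has exactly two nodes, and zero otherwise. This proves the first formula.

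Now take $S=\{a,c\}$, and define the following counts.

- $N_0$ counts forests in which $b$ is joined to $a$ and $K$ has two nodes.
- $N_{pq}$, for $p+q=3$, counts forests separating all terminals, with $p$ nodes joined to $a$ and $q$ to $b$.
- $Y$ counts forests separating all terminals, with one node joined to each.

From the definitions,

$$(U-T)_{b\to a}=N_0+N_{12}+Y/2,\qquad (U-T)_{b\to ac}=-Y.$$

In a forest counted by $Y$, the three paths respect cyclic order. They therefore have equal lengths, and all such forests have the same sign in (F). Hence $Y=Z|u_a\wedge u_b|$. Let $W$ be the sum of the common lengths over these forests, taken with that sign.

Differentiate the minor with rows $(b,i)$ and columns $(a,j)$. Add the results for $j=i+1$ and subtract those for $j=i-1$. The length of the path from $b$ to $a$ cancels, and the planar fact gives

$$Z\big(2C_{ab}\mathcal A-u_a'\wedge u_b+u_a\wedge u_b'\big)=\tfrac23N_0+\tfrac13(N_{12}+N_{21}).$$

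Summing the minors with rows $(i,i+1)$ and columns $(a,b)$ gives

$$Z\big(u_a'\wedge u_b+u_a\wedge u_b'\big)=\tfrac13(N_{12}-N_{21})+2W.$$

Finally, the minor with rows $(1,2,3)$ and columns $(a,b,c)$ gives, using $u_a+u_b+u_c=1$,

$$Z\big(u_a'\wedge u_b+u_a\wedge u_b'+\det(u_a,u_b,1')\big)=3W.$$

Multiply the first two equations by $3/2$, add them, and subtract the third. ∎

Identity (1) reduces $e_2$ to this formula. For $e_3$ the reduction has a small error.

**Lemma 3.** Suppose the polygon has mesh $\varepsilon$ and contains the unit disc $\mathbb D$ about $x=0$. Then the state of

$$E=T_*-3(e_3-4o)-2\big(\langle13\rangle+\langle24\rangle\big)+\sum_i\langle i,i+1\rangle$$

is $O(\varepsilon^{5/2}Z)$, uniformly in the polygon.

*Proof.* By planarity, the nodes in the rootless tree $K$ form a cyclic interval. If there are one, two or three of them, the four terms of $E$ contribute $3-3-2+2$, $\ 2-0-4+2$ or $0-0-2+2$. Otherwise all terms vanish.

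The cancellation respects types unless $b\in K$ and the other nodes meet both root trees. In that case two adjacent nodes are joined to one terminal $p$, and one node is joined to each other terminal. Let $Y_p$ count these forests. Sorting by type gives

$$E_S=0,\qquad E_{b\to a}=Y_c-Y_b,\qquad E_{b\to ac}=2Y_b-Y_a-Y_c .$$

Number the terminals counterclockwise and put $\omega=e^{2\pi\mathrm i/3}$. It suffices to bound $\sum_pY_p\omega^p$.

Take $\Theta=\arg/2\pi$ on $\frac14\mathbb D$, and use step weights $e^{2\pi\mathrm i\xi/3}$. Let $Z_\omega$ be the twisted determinant and $V_p$ the twisted harmonic measures, so $|V_p|\le1$. The complement of a path joining the two boundaries has no cycle around the hole. Thus (F) gives $|Z_\omega V_p|\le Z$ at every node.

Let $D_m$ be the minor of $(V_p)$ at the nodes $m+1,m+2,m+3$. Then $Z_\omega D_m$ counts the forests above in which $m$ belongs to the adjacent pair. Up to a constant phase, the weight of such a forest is $\mathrm i^{-m}\omega^q$, where $q$ is the terminal of node $m+2$. Since $\omega^{p-1}+\omega^{p+1}=-\omega^p$,

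$$\Big|\sum_pY_p\omega^p\Big|=\Big|Z_\omega\sum_m\mathrm i^mD_m\Big|.$$

Up to sign, the last sum is the $4\times4$ determinant with columns $V_a,V_b,V_c,(\mathrm i^{-m})_m$. It therefore involves only the rotational components $V^{(l)}(\mathrm iv)=\mathrm i^lV^{(l)}(v)$ with $l=0,1,2$, each exactly once. We already know that $Z_\omega V^{(0)}=O(Z)$ at the nodes. It remains to show that $V^{(l)}=O(\varepsilon^{5/4})$ there for $l=1,2$.

The function $e^{\mathrm i\arg/3}V^{(l)}$ is discrete harmonic on the cover, and $|V^{(l)}|$ is subharmonic. Let $\mu(s)$ be the maximum of $|V^{(l)}|$ within $s$ lattice units of the origin, and fix $L$. As $s\to\infty$, every subsequential limit of $V^{(l)}(s\,\cdot)/\mu(Ls)$ corresponds to a bounded harmonic function with angular frequencies in $l+\frac13+4\mathbb Z$. These frequencies have modulus at least $4/3$, so the limit is at most $CL^{-4/3}$ on the unit circle.

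For a fixed large $L$, compactness now gives $\mu(s)\le L^{-5/4}\mu(Ls)$ for all $s$ above an absolute constant. Iterating proves the claim. ∎

## 5. Limits of states

We keep the setting of Lemma 3, with $\varepsilon$ below a small constant. Quantities now refer to $H$ itself, and **all states are divided by $Z$**. Put $z_S=Z_S/Z$.

### 5.1 Harmonic functions

For $M\ge1$, call the polygon *$M$-regular* if each wired arc receives a unit flow of energy at most $M$ from the uniform measure on $\frac12\mathbb D$, and the same holds for each free arc in the dual graph. In this section, "bounded" and $O(\cdot)$ allow constants $CM^C$. Thomson's principle and planar duality give, for $k\ge2$,

$$C_{ab}\le4M,\qquad C_{ab}+C_{ac}\ge1/(4M).\tag{2}$$

With $\mathfrak a$ the potential kernel, write

$$G(v,w)=-\mathfrak a\big((v-w)/\varepsilon\big)+\tfrac1{2\pi}\log(1/\varepsilon)+\eta(v,w).$$

By regularity and Harnack's inequality, $\eta$ is bounded and separately harmonic on $(\frac34\mathbb D)^2$. Away from $v$, the function $G_v$ is bounded and has bounded energy. Harmonicity in $v$ gives the same bounds for its difference quotients in $v$. Using difference quotients at the origin, define

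$$j=\nabla_1\eta,\qquad A=\nabla_1\nabla_2\eta,\qquad \tau=\operatorname{tr}A .$$

To choose $\Theta$, take the dual potential with a unit source at a face next to $0$ and flux $1/k$ into each free arc. Interpolate its harmonic conjugate to $\arg/2\pi$ across $\frac14<|w|<\frac12$. This angle function has bounded energy away from $0$.

Say that polygons *converge* if they converge in the Carathéodory sense to a domain $\Omega$, with $M$ bounded and with the tips converging to distinct prime ends. Then $u_a$, $G_v$, its derivatives in $v$, and $\Theta$ converge away from their singularities, both locally uniformly and in energy. The numbers $C_{ab}$ and $z_S$ converge too.

To see this, apply the length–area inequality. It gives, around every prime end, a small crosscut on which a harmonic function of bounded energy and its conjugate have small oscillation. The maximum principle then gives equicontinuity up to the boundary in the uniformizing coordinate. Every limit is constant on the wired arcs, has conjugate constant on the free arcs, and has the prescribed singularity and boundary values or fluxes. These data determine it. Fluxes converge because they are increments of the conjugate, and energies converge by Green's formula.

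### 5.2 Continuum states

In $\Omega$, let $g=(g^1,g^2)=\nabla_vG_v|_{v=0}$. Thus $g(w)=1/(2\pi\bar w)+j+Aw+O(|w|^2)$. Put $v_a=u_a-u_a(0)$ and

$$I_s(f_1,f_2)=\int_{\Omega\setminus s\mathbb D}\nabla\Theta\cdot(f_1\nabla f_2-f_2\nabla f_1).$$

Fourier expansion on circles defines finite parts $\mathcal I$ as $s\to0$:

$$\begin{aligned}I_s(g^1,g^2)&=\frac1{8\pi^2s^2}+\frac\tau{2\pi}\log\frac1s+\mathcal I(g^1,g^2)+o(1),\\ I_s(g,v_a)&=\frac{(\partial_2u_a,-\partial_1u_a)}{2\pi}\log\frac1s+\mathcal I(g,v_a)+o(1).\end{aligned}\tag{3}$$

The integrals $I_s(g,1)$ and $I_s(G_0,1)$ converge, to $\mathcal I(g,1)$ and $\mathcal I(G_0,1)$.

Evaluate $u$ and $\nabla u$ at $0$, and put $d_{ab}=\det(\nabla u_a,\nabla u_b)$. Define states

$$\mathbb 1=(z_S;\ C_{ab};\ 0),\qquad J=(z_Sj;\ C_{ab}j-u_b\nabla u_a;\ 0),$$

$$\Phi=(z_S\tau;\ C_{ab}\tau-\nabla u_a\cdot\nabla u_b;\ 0),\qquad \Psi=\big(z_S\,\mathcal I(g^1,g^2);\ \Psi_{b\to a};\ -\tfrac13|d_{ab}|\big),$$

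where

$$\begin{aligned}\Psi_{b\to a}={}&C_{ab}\,\mathcal I(g^1,g^2)+u_b\det\big(\nabla u_a,\mathcal I(g,1)\big)+\tfrac23\det\big(\nabla u_a,\mathcal I(g,v_b)\big)\\&-\tfrac13\det\big(\mathcal I(g,v_a),\nabla u_b\big)-\tfrac13\mathcal I(G_0,1)\,d_{ab}+\tfrac16|d_{ab}|.\end{aligned}$$

Including the logarithmic terms of (3) in these expressions adds $\frac1{2\pi}\log(1/s)\,\Phi$ to $\Psi$.

The state $\Psi$ does not depend on how $\arg/2\pi$ is extended to an angle function. Indeed, modulo constants, two extensions differ by a function that vanishes on the wired arcs and equals some constant $t$ near $0$. By Green's formula, this changes $\mathcal I(g,v_a)$ by $-t\nabla u_a$ and $\mathcal I(G_0,1)$ by $-t$, and leaves the other finite parts unchanged. These changes cancel in $\Psi$.

**Lemma 4.** Let $f$ be conformal with $f(0)=0$, and let tildes refer to $f(\Omega)$. Then $\tilde{\mathbb 1}=\mathbb 1$. If $f(w)=\lambda w$, then

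$$\Phi=|\lambda|^2\tilde\Phi,\qquad J=\bar\lambda\tilde J,\qquad \Psi=|\lambda|^2\Big(\tilde\Psi-\frac{\log|\lambda|}{2\pi}\tilde\Phi\Big).$$

If $f(w)=w+qw^2+\cdots$, then

$$\tilde\Phi=\Phi,\qquad \tilde J=J+\frac{\bar q}{2\pi}\mathbb 1,\qquad \tilde\Psi=\Psi+\frac{\operatorname{Re}(qJ)}{2\pi}+\frac{|q|^2}{8\pi^2}\mathbb 1 .$$

*Proof.* Conformal invariance of $G$, $u_a$ and $C_{ab}$ gives everything except the last formula.

The forms $*(f_1\,df_2-f_2\,df_1)$ for our pairs are closed away from $0$. By Stokes' theorem, the change in $I_s$ is the mean of a primitive over $w=f^{-1}(se^{\mathrm i\theta})$ minus its mean over $w=se^{\mathrm i\theta}$. Logarithmic and angular singularities contribute $o(1)$.

Poles occur only for the pairs $(g^1,g^2)$, $(g^1,1)$ and $(g^2,1)$. The polar parts of their primitives are, respectively,

$$\frac1{8\pi^2|w|^2}+\frac{\operatorname{Re}(j/w)}{2\pi},\qquad-\frac{\operatorname{Im}(1/w)}{2\pi},\qquad-\frac{\operatorname{Re}(1/w)}{2\pi}.$$

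We have $1/f^{-1}(\zeta)=1/\zeta+q+O(\zeta)$, with holomorphic remainder. Hence $\mathcal I(g^1,g^2)$ changes by $|q|^2/8\pi^2+\operatorname{Re}(qj)/2\pi$, and $\det(\nabla u_a,\mathcal I(g,1))$ changes by $-\operatorname{Re}(q\nabla u_a)/2\pi$. Substitution gives the formula. ∎

### 5.3 Convergence

**Proposition 5.** There are constants $p_m,\beta_m$, with $p_1=P_1$, $\beta_1=1$ and $\beta_2=0$, such that the states of

$$\varepsilon^{-2}\big[\mathsf h_m-p_me_1-\alpha_m\log(1/\varepsilon)(\mathsf h_1-p_1e_1)\big],\qquad \rho^\varepsilon,\qquad e_1$$

are bounded by $CM^C$. Along convergent polygons they converge to $\alpha_m\psi+\beta_m\phi$, $\rho$ and $\mathbb 1$, where

$$\phi=-\pi P_1\Phi,\qquad \rho=\tfrac{\pi P_1}2J,\qquad \psi=-2\pi^2P_1\Psi+\Psi_0,$$

and $\Psi_0$ transforms like $\Phi$. By Lemma 4, these states obey the substitutions in the Theorem.

*Proof.* Write $\operatorname{Lin}(\cdots)$ for a linear combination of the listed quantities whose coefficients do not depend on the polygon, on $S$ or on $\varepsilon$. Let $\partial\eta$ and $\partial u$ stand for the differences $\eta(i,0)-\eta(0,0)$ and $u(i)-u(0)$ at the nodes.

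Let $\mathcal I_\varepsilon$ be $\mathcal I$ plus the logarithmic term of (3) at $s=\varepsilon$. In $\operatorname{Lin}$ terms and in coefficients of logarithms we always use the *lattice* quantities. For this reason no rate of convergence is needed.

*Step 1: the form $I$ in $H$.* Put $g_i=G_i-G_0$, and set $\xi=0$ on the edges at $0$. We claim that

$$\begin{aligned}I(g_i,g_l)&=\varepsilon^2\det(\nu_i,\nu_l)\,\mathcal I_\varepsilon(g^1,g^2)+\operatorname{Lin}(1,\partial\eta,\varepsilon^2A)+o(\varepsilon^2),\\ I(g_i,v_a)&=\varepsilon\,\nu_i\cdot\mathcal I_\varepsilon(g,v_a)+\operatorname{Lin}(\varepsilon\nabla u_a)+o(\varepsilon),\\ I(g_i,1)&=\varepsilon\,\nu_i\cdot\mathcal I(g,1)+\operatorname{Lin}(1)+o(\varepsilon),\\ I(G_0,1)&=\mathcal I(G_0,1)+o(1).\end{aligned}\tag{4}$$

Split each sum at $|w|=s$. After scaling, the outer part converges to $I_s$ by Section 5.1. Inside, use lattice units $y=w/\varepsilon$, so that $\xi=O(|y|^{-1})$. Write $g_i=\gamma_i+\eta_i$, where $\gamma_i$ is the full-plane dipole. Then

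$$\gamma_i=\frac{\nu_i\cdot y}{2\pi|y|^2}+O(|y|^{-2}),\qquad \eta_i=\eta_i(0)+\varepsilon^2\nu_i\cdot Ay+O(\varepsilon^3|y|^2),$$

with the corresponding estimates for differences, and $\eta_i(0)=O(\varepsilon)$. The inner part of $I(g_i,g_l)$ has four contributions.

- Two dipoles give an absolutely convergent lattice sum minus its tail. Up to $o(\varepsilon^2)$, the tail cancels the $s^{-2}$ term of (3).
- A dipole and the constant $1$ give an absolutely convergent sum. Its tail is $o(\varepsilon)$, since the leading summand has zero angular mean. This sum is multiplied by $\eta_i(0)$ or $\eta_l(0)$.
- A dipole and a linear function give a summand homogeneous of degree $-2$, up to $O(|y|^{-3})$. The sum is a multiple of $\log(s/\varepsilon)$, with the coefficient in (3), plus a constant and $o(1)$.
- Everything else is $O(s\varepsilon^2)$.

Let $\varepsilon\to0$ and then $s\to0$. The second and third lines of (4) follow from the same sums. In the fourth, the potential kernel contributes zero by reflection symmetry, and $\eta$ contributes $O(s)$.

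Keeping $s$ fixed instead shows that (4) holds in every $M$-regular polygon, with the finite parts and the errors replaced by bounded quantities.

*Step 2: modifying the graph.* Deleting $x$ is equivalent to deleting three of its edges. This operation, and the identification of nodes, are finite-rank perturbations of the Laplacian. They change forest counts by factors bounded above and below, so the matrices in the resolvent formula have bounded inverses. With hats denoting the modified graph, that formula gives

$$\hat G_i=G_0+\sum_lc_{il}g_l,\qquad \hat u_a(i)=u_a(0)+\sum_lc_{il}\big(u_a(l)-u_a(0)\big),$$

$$\hat u_a=u_a+\sum_l\big(\operatorname{Lin}(\varepsilon\nabla u_a)+O(\varepsilon^2)\big)g_l .$$

Here $c_{il}=\operatorname{Lin}(1)+O(\varepsilon)$. Both $c_{il}-c_{1l}$ and $\hat Z_S/Z_S$ have the form $\operatorname{Lin}(1,\varepsilon^2A)+O(\varepsilon^3)$. Also $\hat C_{ab}=C_{ab}+\operatorname{Lin}(\varepsilon^2\nabla u_a\otimes\nabla u_b)+O(\varepsilon^3)$.

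The vectors $\chi(i)=\lim\sum_lc_{il}\nu_l$ are the harmonic coordinates of the nodes in the modified infinite lattice. Define the *weight* of $T$ by

$$\sigma=\lim(\hat Z/Z)\,\det\big(\chi(2)-\chi(1),\ \chi(3)-\chi(1)\big).$$

Adjust $\Theta$ at the nodes, equivariantly under lattice symmetries, so that Lemma 2 applies. This changes $I$ by a fixed antisymmetric form in finitely many values near $0$. Such a form only adds $\operatorname{Lin}$ terms of the listed kinds to the first three lines of (4), and a constant to the fourth.

Substitute $\hat u_a=u_a(0)+\hat v_a$ in Lemma 2. The terms after $3C_{ab}\mathcal A$ become

$$3u_b(0)\,\hat v_a\wedge1'+2\hat v_a\wedge\hat v_b'-\hat v_a'\wedge\hat v_b-\det(\hat v_a,\hat v_b,1')+\tfrac12|\hat v_a\wedge\hat v_b|.$$

By (4), the state of $T$ is therefore

$$-3\sigma\varepsilon^2\Big(\Psi+\frac{\log(1/\varepsilon)}{2\pi}\Phi\Big)+(z_S\ell;\ C_{ab}\ell+\ell';\ 0)+o(\varepsilon^2),\tag{5}$$

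where $\ell=\operatorname{Lin}(1,\partial\eta,\varepsilon^2A)$ and $\ell'=\operatorname{Lin}\big(u_b(0)\,\partial u_a,\ \varepsilon^2\nabla u_a\otimes\nabla u_b\big)$. Undirected gadgets have the same expansion, with $\sigma=0$ and error $O(\varepsilon^3)$. By (1) and Lemma 3, every $\mathsf h_m$ has an expansion (5), with weights added linearly.

*Step 3: symmetry.* Each $\mathsf h_m$ is invariant under the symmetries of the square, and hence so are its forms $\ell$ and $\ell'$. Here we use that a reflection reverses both $\xi$ and the cyclic order of the nodes, which preserves the formulas of Lemma 2.

An invariant combination of $\partial\eta$, or of $\partial u_a$, is a discrete Laplacian and vanishes. Thus

$$\ell=p+c\,\varepsilon^2\tau,\qquad \ell'=c'\varepsilon^2\,\nabla u_a\cdot\nabla u_b .$$

For a combination of weight zero we have $c'=-c$. To see this, take a two-terminal polygon and compare the two formulas for the entry $b\to a$, that is, for $S=\{a\}$. In this case $z_S=C_{ab}$ and $\nabla u_a=-\nabla u_b\ne0$, and releasing the root $b$ increases $\tau$ by $|\nabla u_b|^2/C_{ab}$. So a combination of weight zero has state $p\mathbb 1+c\varepsilon^2\Phi+o(\varepsilon^2)$.

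*Step 4: the constants.* We have $\mathfrak a(1,0)=1/4$, $\mathfrak a(1,1)=1/\pi$ and $\mathfrak a(2,0)=1-2/\pi$. On the four nodes, the full-plane Green operator therefore has eigenvalue $y=1-2/\pi$ on the two dipole vectors, and $y'=4/\pi-1$ on the alternating vector.

For the deletion of $x$, the transfer-current determinant is

$$\frac{\hat Z}Z=\frac14(1-y)^2(1-y')\Big(1-\frac{2\varepsilon^2\tau}{1-y}\Big)+O(\varepsilon^3)=P_1(1-\pi\varepsilon^2\tau)+O(\varepsilon^3).$$

Thus $\mathsf h_1$ has state $P_1\mathbb 1-\pi P_1\varepsilon^2\Phi+O(\varepsilon^3)$.

After the deletion, $\chi(i)=\nu_i/(1-y)=\frac\pi2\nu_i$, and the alternating eigenvalue is $\gamma=y'/(1-y')=\frac{4-\pi}{2(\pi-2)}$. Each triple in $T_*$ has weight $\sigma_0=\pi^2P_1/2$. Identifying nodes $3$ and $4$ is a further rank-one change, and $T^{34}$ has weight

$$P_1\big|\det(1,\operatorname{Re}\chi,\operatorname{Im}\chi,\hat G_3-\hat G_4)\big|=2\gamma\sigma_0,$$

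where the determinant is taken over the four nodes before identification. So $e_3$ has weight $\frac43\sigma_0$ and $e_2$ has weight $4(1+\gamma)\sigma_0$. By Lemma 1, $\mathsf h_m$ has weight $\frac23\pi^2P_1\alpha_m$.

The logarithm in (5) is therefore cancelled by the stated multiple of $\mathsf h_1-P_1e_1$. For $m=2$ the limit is $-2\pi^2P_1\Psi+\Psi_0$, where $\Psi_0$ collects the terms in $\tau$ and $\nabla u_a\cdot\nabla u_b$. For the other heights, apply Step 3 to $\mathsf h_m-\alpha_m\mathsf h_2$, which has weight zero.

Finally, (F) shows that $b_{\{i\}}$ has state

$$\Big(z_S\big(G(0,0)-G(i,0)\big);\ \ C_{ab}\big(G(0,0)-G(i,0)\big)+u_b(0)\big(u_a(i)-u_a(0)\big);\ \ 0\Big).$$

This equals $\frac14\mathbb 1-\varepsilon\,\nu_i\cdot J+O(\varepsilon^2)$, which gives the claim for $\rho^\varepsilon$. ∎

## 6. Estimates for the spanning tree

In Lemmas 6 and 7 we use lattice units and put $Q_r=[-r,r]^2$. We ignore shifts of radii by one unit.

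**Lemma 6.** Given any configuration outside $Q_{8R}$, the law of the tree in $Q_R$ is within a constant factor of its law under the wired UST of $Q_{8R}$.

*Proof.* Let $\mathcal E_\omega$ be the energy form on functions on $\partial Q_R$ modulo constants, defined by harmonic extension to the annulus with outer identifications $\omega$. By the matrix-tree theorem, an admissible forest $F$ in $Q_R$ has probability proportional to the determinant of $\mathcal E_\omega$ on the functions constant on components of $F$.

Since $\mathcal E_{\rm free}\le\mathcal E_\omega\le\mathcal E_{\rm wired}$, it suffices to bound $\operatorname{tr}\mathcal E_{\rm free}^{-1}(\mathcal E_{\rm wired}-\mathcal E_{\rm free})$.

Cut off a free harmonic extension $f$ to a constant across $Q_{4R}\setminus Q_{2R}$. By the Poincaré inequality, $(\mathcal E_{\rm wired}-\mathcal E_{\rm free})(f)$ is at most $C$ times the energy of $f$ in this ring. Sum over an orthonormal basis. Each of the $O(R^2)$ edges $e$ of the ring contributes $\sup_f|\nabla_ef|^2/\mathcal E_{\rm free}(f)=O(R^{-2})$. ∎

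We also use Schramm's finiteness argument [25]. Let a set have diameter $O(s)$, and run Wilson's algorithm first from a $ts$-net of its $s$-neighbourhood.

**(N)** With probability at least $1-Ce^{-c/t}$, every branch from the set joins the resulting tree within distance $s$, and the remaining walks needed to sample these branches stay in that neighbourhood.

To prove (N), use successive nets of mesh $2^{-l}ts$ in shrinking neighbourhoods. A walk at stage $l$ travels distance $c2^{-l/2}s$ with probability at most $\exp(-c2^{l/2}/t)$. A union bound finishes the argument.

Taking $t=(\log L)^{-2}$ and applying Beurling's estimate to the net walks gives the following.

**(B)** Suppose the current tree in Wilson's algorithm crosses an annulus of ratio $L$. The conditional probability that some branch crosses this annulus before meeting the current tree is at most $CL^{-c}$.

**Lemma 7.** Let $k(r,R)$ be the number of arcs of the Peano curve in $Q_R$ that meet $Q_r$, and let $L=R/r\ge4$. Uniformly in the configuration outside $Q_{8R}$,

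$$\mathbb E\,k\le C,\qquad \mathbb P(k\ge2)\le CL^{-c},\qquad \mathbb P(k\ge4)\le CL^{-2-c}.$$

*Proof.* Let $\kappa(r,R)$ be the number of components of the tree in $Q_R$ that meet $Q_r$, and let $\kappa^*$ be the dual count. The $k$ arcs cut the square into $k+1$ regions, so $\kappa+\kappa^*\ge k+1$.

*Step 1: bounds for $\kappa$.* Since $\kappa$ decreases when edges are added, we may wire the outside of $Q_R$. Then (N) bounds $\mathbb E\kappa$, and (B) gives $\mathbb P(\kappa\ge2)\le CL^{-c}$. Together with duality, this proves the first two claims.

With this wiring, $\kappa\ge m$ means that $m$ disjoint paths join $\partial Q_r$ to the sink in the annulus. This event is increasing, so we may also delete the interior of $Q_r$.

Fix $v_0\in\partial Q_r$. If $\kappa\ge3$, there are consecutive $v,v'\in\partial Q_r$ such that $v_0,v,v'$ have disjoint branches. As in [11], (F) and planarity express the probability of this event as a sum of $3\times3$ minors of the exit distributions $\mu_{v_0},\mu_v,\mu_{v'}$. It is at most $\|\mu_v-\mu_{v_0}\|_1\|\mu_{v'}-\mu_v\|_1$.

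Let $|f|\le1$ be harmonic in the holed square, and let $f_0$ be harmonic in the full square with the same boundary values. Then $|\nabla f_0|\le C/R$ on $Q_{R/2}$. Test both equations against $f-f_0$, extended into the hole with comparable energy. This shows that $f-f_0$ has energy $O(L^{-2})$. Interior estimates and the maximum principle then bound the oscillation of $f$ on $Q_{2r}$ by $C/L$.

By Hölder continuity and reflection in the sides of the hole, $|f(v')-f(v)|\le CL^{-1}d^{-1}(d/r)^c$, where $d$ is one plus the distance to the nearest corner. Summing over $v$, and then applying (B) for a fourth branch, we obtain

$$\mathbb P(\kappa\ge3)\le CL^{-2},\qquad \mathbb P(\kappa\ge4)\le CL^{-2-c}.\tag{6}$$

*Step 2: four arcs.* By duality and Lemma 6, it suffices to bound $\mathbb P(k\ge4,\ \kappa\ge3)$ in the wired square $Q_{8R}$. Put $s=RL^{-\theta}$, with $\theta>0$ so small that (6) gives $\mathbb P(\kappa(r,s)\ge4)\le CL^{-2-c'}$. We may thus assume $\kappa(r,s)=\kappa(r,R)=3$, an event of probability $O(L^{-2})$.

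Reveal the union $\Gamma$ of the oriented branches from $Q_r$, stopped on leaving $Q_R$. The preceding event is determined by $\Gamma$. On this event, $\Gamma\setminus Q_s$ lies in three disjoint paths crossing $Q_R\setminus Q_r$.

If $k\ge4$, this annulus has four distinct crossing clusters. So some tree path crosses $Q_R\setminus Q_s$ and avoids $\Gamma$. It contains a directed path from $\partial Q_s$ or $\partial Q_R$ to $\partial Q_{\sqrt{sR}}$. We show that the existence of such a path has conditional probability at most $CL^{-c}$.

Given $\Gamma$, the rest of the tree is generated by Wilson's algorithm for the walk that follows the arrows of $\Gamma$ when it meets them. Start from the three endpoints of $\Gamma$. Each visit to $\Gamma$ returns the walk to one of these points.

Consider an excursion from an endpoint that reaches distance $R/4$ without meeting $\Gamma$. Since $\Gamma$ lies in a half-plane, (M) shows that this excursion reaches the sink with probability at least $c$. By Beurling's estimate, it reaches $Q_{\sqrt{sR}}$ with probability at most $CL^{-c}$. So, except with probability $CL^{-c}$, the new parts of these three branches avoid $Q_{\sqrt{sR}}$. Now $\Gamma$ is connected to the sink, and (B) applies to both halves of $Q_R\setminus Q_s$. ∎

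### The exploration

We return to mesh $\delta$. Around a marked point let $B_r$, $r\le r_0$, be concentric discs, or their images under a fixed conformal map. Take $r_0$ small enough that these sets are convex and almost round, and approximate them by unions of tiles.

Reveal all tiles outside $B_{r_0}$. Follow every strand of the Peano curve inward from $\partial B_{r_0}$ until it returns or is about to enter $B_r$. The untraversed triangles in $B_{r_0}$ form a polygon containing $B_r$, with tips on $\partial B_r$. Indeed, untraversed triangles are connected to $B_r$ along the curve, and traversed ones are connected to the outside. These explorations are nested as $r$ decreases.

We use the radii $r_l=2^{-l}\Upsilon r_0$, $l\ge4$, where $\Upsilon$ is an independent uniform variable in $[\frac12,1]$.

**Lemma 8.** The polygon at radius $r_l$ is $M_l$-regular, where every moment of $M_l$ is bounded uniformly in $l$ and $\delta$.

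*Proof.* Write $r=r_l$, and let $dr$ be the least distance between tips. We show that $\mathbb P(d<t)\le Ct^c$. Since $d\ge c\delta/r$, we may assume that $tr/\delta$ is large.

Call a tip *clean* if its strand, after first coming within $\sqrt t\,r$ of $B_r$, has diameter at most $c_0r$, for a small constant $c_0$.

Cut the Peano curve in $B_{2^{1-l}r_0}$ into $N$ pieces of diameter much smaller than $c_02^{-l}r_0$, independently of $\Upsilon$. By Lemma 7 and a covering argument, $\mathbb EN\le C$. If a tip is not clean, then at some cutting time the smallest radius so far attained by its strand lies in $[r,r+C\sqrt t\,r]$. There are at most $2N$ such running minima, and they do not depend on $\Upsilon$. So all tips are clean except with probability $C\sqrt t$.

Now reveal only the strand from one given starting point, and suppose it ends at a clean tip $p$. Let $tr\le s\le\sqrt t\,r/2$. Start a walk on the segment from $p$ to the centre, at distance $3s/2$ from $p$. With probability at least $c$, it leaves $B_r$ on the primal side of the segment and circles $p$ inside $\{s<|z-p|<2s\}$.

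Such a walk first meets the strand on its primal side. Otherwise the walk, the end of the strand and the segment would form a small closed curve separating the centre from $\partial B_{r_0}$, which is impossible.

Condition also on all edges outside this annulus, compare with wired boundary conditions, and use Wilson's algorithm. With conditional probability at least $c$, a tree path in the annulus joins that side of $\partial B_r$ to the primal side of the strand, outside $B_r$. This path shields the arc of $\partial B_r$ between its endpoint and $p$ from all other strands.

Use order $\log(1/t)$ disjoint annuli, and repeat on the dual side. Another tip lies within $tr$ of $p$ with conditional probability at most $Ct^c$. Sum over starting points; the expected number of strands reaching $B_r$ is bounded by Lemma 7. This proves the tail bound for $d$.

Finally, consider circular arcs about a tip with radii between $dr/4$ and $dr/2$. Leaving $B_r$ on either side of the tip, they first meet the boundary of the polygon on the arc belonging to that side. They carry a unit flow of bounded energy. Continuing this flow inside $B_r$ costs at most $C\log(2/d)$. If $dr=O(\delta)$, use the tip itself. So we may take $M_l=C+C|\log d|$. ∎

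## 7. Proof of the Theorem

Choose the sets $B_{r_0}$ around the marked points so small that the enlarged squares required by Lemma 6 are disjoint and lie in the domain. Choose the outer radii independently from a continuous distribution on a small compact interval, and use independent variables $\Upsilon$.

At each site, stop at the first radius $r_l$ whose polygon has at most three terminals. If the radius first falls below a large constant times $\delta$, stop there and call the site *exceptional*.

**Gluing.** Let $g_i$ be the renormalized gadgets of Proposition 5 with $\varepsilon$ replaced by $\delta$, allowing also $\bar\rho^\delta$. Keeping one arrow at each marked site turns a configuration counted by the $b_A$ into a spanning tree. So these configurations can be sorted by the outcome of the exploration.

Fix an outcome, contract the revealed tree edges, and delete the other revealed edges. What remains is the union of the polygons, with some terminals identified with each other or with the sink. Each identified vertex other than the sink has one outgoing edge, which belongs to one of its terminals. Its other terminals are roots of their polygons.

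A directed cycle either lies in one polygon or is a concatenation of paths from terminals to roots. Global acyclicity is therefore determined by the types, and

$$[\![g_1\cdots g_n]\!]=\mathbb E\,\mathcal R_\delta,\qquad \mathcal R_\delta=\frac{\Lambda(\operatorname{state}g_1,\dots,\operatorname{state}g_n)}{\Lambda(\operatorname{state}e_1,\dots,\operatorname{state}e_1)}.\tag{7}$$

The expectation is over the UST and the radii. The multilinear form $\Lambda$ has coefficients $0$ or $1$ and depends only on the identifications.

**Uniform integrability.** At a site stopped at radius $r$, put $W_i=M^Cr^{-2}(1+|\log r|)$. At an exceptional site, put $W_i=\delta^{-2}\log(1/\delta)$. We claim that $|\mathcal R_\delta|\le C\prod_iW_i$.

For this bound we use unnormalized states. Let $Z_i(\pi)$ count the spanning forests of polygon $i$ in which every tree contains a terminal and which induce the partition $\pi$ of the terminals. Let $Z_i$ be this count for the partition into singletons. The denominator in (7) is

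$$\sum_{\pi_1,\dots,\pi_n}N(\pi_1,\dots,\pi_n)\prod_iZ_i(\pi_i),$$

where $N$ indicates that the partitions complete the revealed edges to a spanning tree.

Deleting arrows preserves acyclicity. So the numerator is bounded by the same sum, with $Z_i(\pi_i)$ replaced by $CW_iZ_i$ at ordinary sites (Proposition 5, rescaled), and by $CW_iZ_i(\pi_i)$ at exceptional sites.

At an ordinary site with three terminals,

$$Z(ab|c)=ZC_{ab},\qquad Z(abc)=Z(C_{ab}C_{bc}+C_{bc}C_{ca}+C_{ca}C_{ab}).$$

By (2), $Z_i(\pi)\ge cM^{-2}Z_i$ for all $\pi$ except possibly one partition of the form $ab|c$. With fewer terminals there is no exception. If $N=1$ with the partition $ab|c$, the rest of the tree joins $c$ to $a$ or to $b$. Then $N=1$ also with one of the other two-block partitions. Making this replacement one site at a time proves the claim, after increasing the power of $M$.

By Lemma 7, the exploration goes beyond step $l$ with probability at most $C2^{-(2+c)l}$. Lemma 8 and Hölder's inequality give $\mathbb EW_i^p\le C$ for some $p>1$. Each $W_i$ depends only on the radii and the edges near its own site. Lemma 6 therefore gives

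$$\mathbb E|\mathcal R_\delta|^p\le C.\tag{8}$$

This bound is uniform in $\delta$ and in the graph outside the enlarged squares.

**Smooth domains with a free arc.** First take a domain as in (P), and couple the Peano curves to converge almost surely.

A continuous function has only countably many local extreme values. So, almost surely, none of our random radii is a local extreme value of the radial coordinate along the limit curve. The numbers of strands, their tips and their order along the curve therefore converge, and so do the complementary arcs of the curve.

By Lemma 7, the stopping steps are finite in the limit. The polygons converge in the Carathéodory sense. Their tips are accessible through the convex sets $B_r$, and have distinct limits by the proof of Lemma 8. The identifications between terminals are read from the order of the tips, by following the contours of the revealed clusters. Hence $\Lambda$ is eventually constant.

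Proposition 5 now shows that $\mathcal R_\delta$ converges to the ratio (7) formed with the continuum states. Its denominator is positive by the bounds above. By (8), the expectations converge, and we define $\langle\cdots\rangle$ as their limits.

The left side of (7) does not depend on the shapes used to explore. So we may use discs in one domain and their conformal images in another. Conformal invariance of $\mathrm{SLE}_8$, multilinearity of $\Lambda$ and the transformation law of the states give the substitutions in statement 2. An insertion of $\mathbb 1$ removes the site, since it is the limit of $e_1$.

**General wired domains.** Let $D_t$ be the image of $(1-t)\mathbb D$ under a Riemann map onto $D$. Wire its boundary except for a free arc whose diameter tends to zero with $t$.

Let $K$ be the union of the sets $B_{r_0}$. Given the radii, $\mathcal R_\delta$ depends only on the tree in $K$ and on the connections that the tree outside $K$ makes among $K$ and the sink.

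Run Wilson's algorithm in $D$ and $D_t$ with the same walks. By (N), with probability close to one only a bounded number of the walks needed for the branches from $K$ leave a fixed neighbourhood of $K$. By Beurling's estimate, these walks are unlikely to hit the free arc, to travel far after coming close to $\partial D$, or to approach one another's exit points.

By induction on the walks, the two subtrees then agree except for short terminal pieces near $\partial D$. So the two versions of $\mathcal R_\delta$ agree with probability tending to one as $\delta\to0$ and then $t\to0$.

By (8), the limit in $D$ exists and is the limit of those in $D_t$. Applying covariance to $D_t$ and $f(D_t)$ and letting $t\to0$ gives statement 2.

**The plane.** Compare two wired domains that contain the disc of radius $L$. An edge within distance $O(\sqrt L)$ of the origin has probabilities under the free and wired USTs of this disc differing by $O(\delta^2/L^2)$. This follows from Kirchhoff's formula and the gradient estimate. By monotonicity, the two trees can be coupled to agree in the square of radius $\sqrt L$ with probability $1-O(1/L)$.

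By Lemma 7, with probability $1-O(L^{-c})$ only one Peano arc of that square visits a fixed square containing $K$. All branches from $K$ then leave through a single terminal, so $\mathcal R_\delta$ is determined by the edges of the larger square.

By (8), correlations converge as the domain exhausts $\mathbb C$, uniformly in small $\delta$. This proves statement 3, with $p_m$ in place of $P_m$. Taking $n=1$ in the plane forces $p_m=P_m$. By Lemma 1, all three statements now hold as written. ∎

**Proof of the Corollary.** Take $\delta=1/r$, and write

$$\mathbf 1_{h=m}-P_m=r^{-2}\big(X^\delta_m+\alpha_m\log r\;X_1^\delta\big)$$

at both sites. By [17], the expectation of the product of the two variables $X_1^\delta$ is $-P_1^2/2+O(1/r)$. By the Theorem, the other three expectations converge. Their limits do not depend on the direction of $x$, by rotation covariance. Expanding the product gives the result. ∎

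## References

1. D. Adame-Carrillo, *Discrete symplectic fermions on double dimers and their Virasoro representation*, arXiv:2304.08163.
2. D. Adame-Carrillo, W. M. Ruszel, *The fermionic DGFF and its scaling limit logCFT*, arXiv:2508.03972.
3. S. R. Athreya, A. A. Járai, *Infinite volume limit for the stationary distribution of Abelian sandpile models*, Comm. Math. Phys. 249 (2004).
4. L. Chiarini, A. Cipriani, A. Rapoport, W. Ruszel, *Fermionic Gaussian free field structure in the Abelian sandpile model and uniform spanning tree*, arXiv:2309.08349.
5. D. Dhar, *Self-organized critical state of sandpile automaton models*, Phys. Rev. Lett. 64 (1990).
6. M. Dürre, *Conformal covariance of the Abelian sandpile height one field*, Stochastic Process. Appl. 119 (2009).
7. M. W. Elvidge, A. A. Járai, *Scaling and partial universality of the height zero probability in the 2D Abelian sandpile*, arXiv:2607.26169.
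8. S. Fomin, *Loop-erased walks and total positivity*, Trans. Amer. Math. Soc. 353 (2001).
9. M. Jeng, G. Piroux, P. Ruelle, *Height variables in the Abelian sandpile model: scaling fields and correlations*, arXiv:cond-mat/0609284.
10. A. Kassel, W. Wu, *Transfer current and pattern fields in spanning trees*, Probab. Theory Related Fields 163 (2015).
11. R. Kenyon, *Long-range properties of spanning trees*, J. Math. Phys. 41 (2000).
12. R. Kenyon, D. B. Wilson, *Spanning trees of graphs on surfaces and the intensity of loop-erased random walk on planar graphs*, J. Amer. Math. Soc. 28 (2015).
13. G. F. Lawler, V. Limic, *Random Walk: A Modern Introduction*, Cambridge University Press, 2010.
14. G. F. Lawler, O. Schramm, W. Werner, *Conformal invariance of planar loop-erased random walks and uniform spanning trees*, Ann. Probab. 32 (2004).
15. Q. Liu, J.-N. Herre, P. Baruah, S. Dreizler, C. Karrasch, W. Ruszel, D. Schuricht, *Universal correlations in the Abelian sandpile model*, arXiv:2609.10352.
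16. R. Lyons, Y. Peres, *Probability on Trees and Networks*, Cambridge University Press, 2016.
17. S. N. Majumdar, D. Dhar, *Height correlations in the Abelian sandpile model*, J. Phys. A 24 (1991).
18. S. N. Majumdar, D. Dhar, *Equivalence between the Abelian sandpile model and the $q\to0$ limit of the Potts model*, Physica A 185 (1992).
19. R. Masson, *The growth exponent for planar loop-erased random walk*, Electron. J. Probab. 14 (2009), arXiv:0806.0357.
20. G. Piroux, P. Ruelle, *Logarithmic scaling for height variables in the Abelian sandpile model*, Phys. Lett. B 607 (2005).
21. V. S. Poghosyan, S. Y. Grigorev, V. B. Priezzhev, P. Ruelle, *Logarithmic two-point correlators in the Abelian sandpile model*, arXiv:1005.2088.
22. A. Poncelet, P. Ruelle, *Multipoint correlators in the Abelian sandpile model*, arXiv:1707.09296.
23. V. B. Priezzhev, *Structure of two-dimensional sandpile. I. Height probabilities*, J. Stat. Phys. 74 (1994).
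24. P. Ruelle, *Sandpile models in the large*, arXiv:2102.12508.
25. O. Schramm, *Scaling limits of loop-erased random walks and uniform spanning trees*, Israel J. Math. 118 (2000).
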